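\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\re}{Re}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}

\title[Standard conjectures for morphisms and LG models]{Standard conjectures for projective morphisms and Landau--Ginzburg models}
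\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y\to S$ be a projective morphism from a smooth complex variety. We prove that the inverse of the relative Lefschetz operator is algebraic if the fibers are dominated by varieties satisfying the Lefschetz standard conjecture. The same holds, with no condition on the fibers, if the defect of semismallness is at most two. Taking vanishing cycles gives the standard conjectures for Landau--Ginzburg models on $Y$ with arbitrary proper critical locus. For the $P$-field potential, this shows that Grothendieck's standard conjectures pass to zero loci of many bundles that are not ample.
\end{abstract}
\maketitle

\section{Introduction}

Let $X\subset Z$ be the zero locus of a transversal section $s$ of a vector bundle $E$. Landau--Ginzburg theory replaces $X$ by the pair
\begin{equation}\label{pfield}
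Y=\Tot(E^\vee),\qquad W(z,p)=\langle p,s(z)\rangle .
\end{equation}
H.-L. Chang and J. Li \cite{CL} showed that the Gromov--Witten invariants of the quintic can be read off from this pair. H.-L. Chang and M.-L. Li \cite{CML} proved that for any smooth hypersurface the virtual cycles themselves can be, and \cite{KO,CJW} treat other zero loci. So the passage from $X$ to $(Y,W)$ respects algebraic cycles, and $Y$ does not involve the equations of $X$.

In this paper we use that passage to construct cycles. The cycles we want are those predicted by Grothendieck's Lefschetz standard conjecture $B(X)$, which over $\CC$ implies the other standard conjectures \cite{Kl}. If $E$ is ample, $B(X)$ follows from $B(Z)$ by the weak Lefschetz theorem. Otherwise $X$ can have cohomology below the middle degree that does not come from $Z$. We find the missing cycles on $Y\times_SY$, where $S$ is the affinization of $Y$. They do not depend on $W$, so they serve all potentials at once.

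The first step concerns an arbitrary projective morphism $\pi:Y\to S$, where $Y$ is smooth, or an orbifold, of dimension $d$. Let $\eta$ be the class of a $\pi$-ample line bundle and put
$$K=R\pi_*\QQ_Y[d],\qquad P^k={}^pH^k(K).$$
The relative hard Lefschetz theorem says that $\eta^k:P^{-k}\to P^k$ is an isomorphism. We say that \emph{$B(\pi)$ holds} if, for every $k\ge1$, the inverse is induced by an algebraic cycle on $Y\times_SY$. When $S$ is a point this is $B(Y)$.

We use the notion of a projective scheme \emph{of Lefschetz type} (Definition \ref{type}). It includes every image of a smooth projective scheme satisfying $B$, and therefore every projective scheme of dimension at most two.

\begin{theo}\label{theo1}
Suppose that for every irreducible closed $S'\subset\pi(Y)$, the fiber $F$ over a very general point of $S'$ satisfies one of the following:
\begin{enumerate}
\item[(a)] $F$ is of Lefschetz type;
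\item[(b)] $2\dim F+\dim S'\le d+2$.
\end{enumerate}
Then $B(\pi)$ holds. Moreover there is a decomposition $K\cong\bigoplus_kP^k[-k]$ whose projectors are algebraic cycles on $Y\times_SY$.
\end{theo}

Thus $B(\pi)$ holds unconditionally when $\dim Y\times_SY\le d+2$. Also, $B(\pi)$ for all morphisms with fibers of dimension at most $f$ is equivalent to $B$ for varieties of dimension at most $f$.

Now let $S$ be affine, and let $W\in\cO(S)$ be nonconstant on $Y$. We call $(Y,W)$ a \emph{Landau--Ginzburg model} if the critical locus of $W$ in $Y_0=(W=0)\subset Y$ is proper. That locus may be singular or nonreduced. The state space is the vanishing cohomology
$$\cH^k=H^k(Y_0,\phi_W\QQ_Y[d]).$$
Cycles on $Y_0$ have classes in $\cH$. We write $\cA^k\subset\cH^k$ for their span.

\begin{theo}\label{theo2}
Let $(Y,W)$ be a Landau--Ginzburg model for which $B(\pi)$ holds. For every $k\ge0$, the map $\eta^k:\cA^{-k}\to\cA^k$ is bijective and the duality pairing $\cA^{-k}\times\cA^k\to\QQ$ is perfect. In other words, numerical and homological equivalence agree on $(Y,W)$.
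\end{theo}

The Appendix shows that this applies to gauged linear sigma models in every phase with finite stabilizers, including the hybrid phases. For the model \eqref{pfield} we obtain the conjectures in their classical form. Recall that $E$ is semiample if $\cO_{\PP(E)}(1)$ is.

\begin{theo}\label{theo3}
Let $Z$ be a smooth projective variety and $E$ a semiample bundle on $Z$. If the affinization map $\pi$ of $\Tot(E^\vee)$ satisfies $B(\pi)$, then the standard conjectures hold for the zero locus of every transversal section of $E$.
\end{theo}

\begin{coro}\label{coro}
The standard conjectures hold for the following varieties.
\begin{enumerate}
\item Transversal zero loci of bundles that are $2$-ample in the sense of \cite{So}, on any smooth projective variety satisfying $B$.
\item Transversal zero loci of
$$E=\bigoplus_i S_{\lambda_i}U^\vee\otimes S_{\mu_i}Q\otimes G_i$$
on the Grassmann bundle of a vector bundle $A$ over $M$. Here $M$ is smooth projective and satisfies $B$; $U$ and $Q$ are the tautological subbundle and quotient; and the $G_i$ are bundles on $M$ such that $\bigoplus_iS_{\lambda_i}A^\vee\otimes S_{\mu_i}A\otimes G_i$ is ample.
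\item The Brill--Noether varieties $G^r_e(C)$ of a Petri general curve $C$.
\end{enumerate}
\end{coro}

Several earlier works are close to ours. Relative correspondences were introduced by Corti and Hanamura \cite{CH}, who derived a motivic decomposition theorem from the conjectures of Grothendieck and Murre. De Cataldo and Migliorini treated semismall maps \cite{dCM2} and showed that in general the projectors are motivated cycles \cite{dCM3}. Their refined intersection forms \cite{dCM1} are the basis of Section 2.3. A relative Lefschetz conjecture is studied for Lagrangian fibrations in \cite{ACLS}. For an isolated singularity, the counterpart of Theorem \ref{theo2} for matrix factorizations is due to Brown and Walker \cite{BW}, and we follow them in using the polarization of vanishing cohomology. The isomorphism in Proposition \ref{compare} is dimensional reduction \cite[Thm.\,A.1]{Da}.

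Our results have clear limits. We do not prove the standard conjectures in general, since Theorem \ref{theo1} assumes them for the large fibers. All statements are modulo homological equivalence. They concern the target $(Y,W)$, and we compute no new quasimap invariants.

\medskip
\noindent{\bf Notation.} Varieties are quasi-projective over $\CC$. Cycles and cohomology have rational coefficients, and Tate twists are omitted. An orbifold is a variety that is the coarse space of a smooth separated Deligne--Mumford quotient stack. Its critical points and refined intersection products \cite{Vi} are taken on the stack. Orbifolds are needed only in the Appendix.

\section{Correspondences over a base}

\subsection{The standard conjectures}
Let $T$ be smooth projective of dimension $n$. Conjecture $B(T)$ holds if and only if, for each $k\geq 1$, some algebraic correspondence induces an isomorphism $H^{n+k}(T)\to H^{n-k}(T)$. It is known for curves, surfaces and abelian varieties, and it is preserved by products and Grassmann bundles. It implies that numerical and homological equivalence agree on $T\times T$. For these facts see \cite{Kl,Ar}. By \cite{Ja}, the algebraic self-correspondences of $T$ modulo homological equivalence then form a semisimple algebra. This remains true for disjoint unions of such varieties.

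If $F$ is a projective scheme, $H_j(F)$ has weights $\ge-j$. We call $W_{-j}H_j(F)$ the \emph{pure part}. It is the image of $H_j(T)$ for any surjection $T\to F$ with $T$ smooth projective \cite[Prop.\,8.2.5]{De}.

\begin{defi}\label{type}
A projective scheme $F$ is of Lefschetz type if there are finitely many smooth projective varieties $T_i$ satisfying $B$, and pure-dimensional cycles on $T_i\times F$, such that the images of the induced maps $H_*(T_i)\to H_*(F)$ span the pure part.
\end{defi}

For example, $F$ is of Lefschetz type if the pure part is spanned by algebraic cycles: take the $T_i$ to be points.

\subsection{Relative correspondences}
There is a natural isomorphism
\begin{equation}\label{conv}
H^{\BM}_{2d-j}(Y\times_SY)\cong\Hom(K,K[j]),
\end{equation}
which turns convolution into composition; see \cite[\S8.6]{CG} and \cite{CH}. We call a morphism $K\to K[j]$ \emph{algebraic} if it is the class of a cycle. Convolution is a refined intersection followed by a proper pushforward, so algebraic morphisms are closed under composition. The morphism $\eta:K\to K[2]$ is algebraic.

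If $i:S'\to S$ is a closed embedding, then
\begin{equation}\label{costalk}
H^j(S',i^!K)=H^{\BM}_{d-j}(\pi^{-1}S').
\end{equation}
The classes \eqref{conv} act on these groups by convolution. Hence algebraic morphisms send cycle classes to cycle classes.

The decomposition theorem \cite{BBD,Sa1} gives
\begin{equation}\label{decomp}
K\cong\bigoplus_kP^k[-k],\qquad P^k=\bigoplus_\alpha P^k_\alpha .
\end{equation}
Here $P^k_\alpha$ is the intersection complex of a local system on a dense open subset of an irreducible closed set $S_\alpha$. The $S_\alpha$ are distinct and finite in number. A morphism $P^j\to P^k$ sends $P^j_\alpha$ to $P^k_\alpha$. Its restriction to $P^j_\alpha$ is determined by its stalk at one general point of $S_\alpha$.

\subsection{Restriction to a slice}
Fix $\alpha$ and a general point $t\in S_\alpha$. Put $F=\pi^{-1}(t)$ and $m=d-\dim S_\alpha$. Let $\Sigma$ be a normal slice to $S_\alpha$ at $t$, cut out near $t$ by $\dim S_\alpha$ general hypersurfaces through $t$. Then $Y_\Sigma=\pi^{-1}\Sigma$ is an orbifold of dimension $m$, and
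$$K_\Sigma:=R\pi_*\QQ_{Y_\Sigma}[m]=K|_\Sigma[-\dim S_\alpha].$$
Restriction to $\Sigma$ takes \eqref{decomp} to the decomposition of $K_\Sigma$; see \cite{dCM1}. The summands $P^k_\alpha$ become exactly the summands supported at $t$. On the left side of \eqref{conv}, restriction is the refined Gysin map.

Let $i:\{t\}\to\Sigma$. The natural map $i^!K_\Sigma\to i^*K_\Sigma$ gives
$$\iota:H_{m-k}(F)\lra H^{m+k}(F),$$
which is the intersection pairing of $Y_\Sigma$ on the homology of $F$. Let $\cL^k\subset H^{m+k}(F)$ be its image. As $t$ varies in a dense open subset of $S_\alpha$, the maps $\iota$ form a morphism of local systems.

\begin{lemm}\label{slice}
The space $\cL^k$ is pure of weight $m+k$, and it is the stalk at $t$ of the local system of $P^k_\alpha$. Under this identification $\eta$ acts by cup product. A class $\theta\in H_{2m+2k}(F\times F)$, regarded both as a relative correspondence over $\Sigma$ and as a map $H^{m+k}(F)\to H_{m+k}(F)$, acts by $\iota\theta:\cL^k\to\cL^{-k}$.
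\end{lemm}

\begin{proof}
The map $\iota$ is the morphism of mixed Hodge structures $H^{m+k}_F(Y_\Sigma)\to H^{m+k}(F)$. Its source has weights $\ge m+k$ and its target has weights $\le m+k$. So $\cL^k$ is pure.

Let $I$ be an intersection complex with support of positive dimension. Then $i^!I$ lies in positive degrees and $i^*I$ in negative degrees, so $i^!I\to i^*I$ is zero on cohomology. For a summand supported at $t$ the same map is an isomorphism. Hence $\iota$ is the projection of $H_*(F)$ to the summands supported at $t$, followed by their inclusion in $H^*(F)$. This identifies the stalk with $\cL^k$. Cup product with $\eta$ preserves the image of $\iota$, which gives the claim about $\eta$. Finally, $\theta$ acts on $K_\Sigma$ as the composite
$$K_\Sigma\lra i_*i^*K_\Sigma\xrightarrow{\ \theta\ }i_*i^!K_\Sigma[-2k]\lra K_\Sigma[-2k].$$
On the summands supported at $t$ this is inclusion, then $\theta$, then projection.
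\end{proof}

By relative hard Lefschetz, $\eta^k:\cL^{-k}\to\cL^k$ is therefore bijective.

\section{The relative Lefschetz operator}

We invert $\eta^k$ on one fiber, spread the resulting cycle over $S_\alpha$, and then combine the supports. Fix $k\ge1$.

\subsection{The cycle on one fiber}

\begin{lemm}\label{fiber}
In the situation of Section 2.3, suppose that $F$ is of Lefschetz type or that $2\dim F\le m+2$. Then there is a cycle $\theta$ of dimension $m+k$ on $F\times F$ such that
\begin{equation}\label{star}
\iota\,\theta\,\eta^kx=x\qquad\text{for all }x\in\cL^{-k}.
\end{equation}
\end{lemm}

\begin{proof}
In the first case let $T=\coprod T_i$ be as in Definition \ref{type}. In the second case let $T$ be the disjoint union of resolutions of the irreducible components of $F$. Put $H=H_*(T)$, and let $a:H\to H_*(F)$ be the induced map. We shift the grading on each $H_*(T_i)$ so that $a$ preserves degrees.

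The image of $a$ is the pure part. So the kernel of the transpose $a^t:H^j(F)\to(H_j)^\vee$ is $W_{j-1}H^j(F)$. Since each $\cL^j$ is pure, strictness of $\iota$ for the weight filtration gives
\begin{equation}\label{pure}
\im\iota=\im(\iota a),\qquad a^t\text{ is injective on }\im\iota .
\end{equation}
Consider
$$g=a^t\eta^k\iota a:H\lra H^\vee .$$
It is the bilinear form $(y,y')\mapsto\eta^k\cdot a(y)\cdot a(y')$, computed in $Y_\Sigma$. This form is an algebraic correspondence on $T\times T$. Indeed, we intersect $\eta^k$ and two copies of the cycle defining $a$ in $T\times Y_\Sigma\times T$. The product is supported on the proper scheme $T\times F\times T$, and we push it forward. The map $g$ sends $H_j$ to $(H_{2m+2k-j})^\vee$.

We claim that there is an algebraic correspondence $h:H^\vee\to H$, sending each $(H_j)^\vee$ to $H_{2m+2k-j}$, with $ghg=g$ on $H_{m+k}$.

In the first case the algebra of correspondences of $T$ is semisimple, so some algebraic $h$ satisfies $ghg=g$. Split $h$ into cycles of pure dimension on the $T_i\times T_j$ and keep those of the required degree. Since $g$ is homogeneous, the equation still holds.

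In the second case $g:H_{m+k}(T)\to H^{m+k}(T)$ is a morphism of polarizable Hodge structures. These form a semisimple category, so there is a Hodge class $h\in H_{m+k}(T)\otimes H_{m+k}(T)$ with $ghg=g$ on $H_{m+k}(T)$. We have $m+k\ge2\dim F-1$. Hence on each component of $T$ the group $H_{m+k}$ is zero, or is Poincar\'e dual to $H^0$ or $H^1$. So $h$ has cohomological degree at most two on each component of $T\times T$. It is algebraic by the Lefschetz $(1,1)$ theorem. This proves the claim.

Put $\theta=aha^t$. It is the class of a cycle of dimension $m+k$ on $F\times F$. Let $x\in\cL^{-k}$. By \eqref{pure} we can write $x=\iota ay$ with $y\in H_{m+k}$. Then
$$a^t\eta^k(\iota\theta\eta^kx)=ghgy=gy=a^t\eta^kx .$$
Both $\iota\theta\eta^kx$ and $x$ lie in $\cL^{-k}$. On this space $a^t\eta^k$ is injective, by \eqref{pure} and relative hard Lefschetz. This proves \eqref{star}.
\end{proof}

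\subsection{Spreading over a support}

\begin{lemm}\label{spread}
Under the hypothesis of Theorem \ref{theo1}, for each $\alpha$ there is an algebraic morphism $\Theta_\alpha:K\to K[-2k]$ such that $\Theta_\alpha\eta^k$ is the identity on $P^{-k}_\alpha$.
\end{lemm}

\begin{proof}
All the data are defined over a countable algebraically closed subfield of $\CC$. Choose $t\in S_\alpha$ generic over this field, with fiber satisfying (a) or (b). For $S'=S_\alpha$, condition (b) reads $2\dim F\le m+2$. So Lemma \ref{fiber} gives a cycle $\theta$ on $F\times F$.

The cycle $\theta$ is defined over a finitely generated extension of the function field of $S_\alpha$. It is therefore a member of a flat family of cycles $\theta_u$ on the fibers of $Y\times_SY\to S$, where $u$ ranges over a smooth irreducible variety $R$ dominating $S_\alpha$. We may shrink $R$, keeping the member $\theta$, so that the homology groups of the fibers form local systems and $\iota$, $\eta$, $[\theta_u]$ are flat sections. Then \eqref{star} holds for every $u\in R$.

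Choose a subvariety $R'\subset R$ that is finite \'etale, of some degree $c>0$, over a dense open subset of $S_\alpha$. Push the family over $R'$ forward to $Y\times_SY$, take its closure, and divide by $c$. This gives a cycle $\Theta_\alpha$ of dimension $m+k+\dim S_\alpha=d+k$. Its restriction to the slice at a general point of $S_\alpha$ is an average of $c$ cycles satisfying \eqref{star}, so it satisfies \eqref{star}. By Lemma \ref{slice}, $\Theta_\alpha\eta^k$ is the identity on a general stalk of $P^{-k}_\alpha$, and hence on $P^{-k}_\alpha$.
\end{proof}

\subsection{Combining the supports}

\begin{proof}[Proof of Theorem \ref{theo1}]
Each operator $1-\Theta_\alpha\eta^k$ preserves all the summands $P^{-k}_\beta$ and kills $P^{-k}_\alpha$. So their product, taken in any order, is zero on $P^{-k}$. Expanding the product gives
$$\prod_\alpha(1-\Theta_\alpha\eta^k)=1-\Lambda_k\eta^k,$$
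where $\Lambda_k:K\to K[-2k]$ is a noncommutative polynomial in $\eta$ and the $\Theta_\alpha$. Thus $\Lambda_k$ is algebraic and induces the inverse of $\eta^k:P^{-k}\to P^k$. This proves $B(\pi)$.

For the projectors, let $D$ be the finite-dimensional algebra of algebraic endomorphisms of $K$. Let $\bar D$ be its image in the endomorphisms of $\bigoplus_jP^j$. We show by descending induction on $|j|$ that the projector $p_j$ onto $P^j$ lies in $\bar D$. Assume this for $|j|>k\geq 1$, and put $e=1-\sum_{|j|>k}p_j$. Then
$$p_{-k}=e\Lambda_ke\,\eta^ke,\qquad p_k=e\,\eta^ke\Lambda_ke .$$
At the last step $p_0=1-\sum_{j\ne0}p_j$.

A morphism inducing zero on all perverse cohomology is strictly triangular with respect to \eqref{decomp}. So the kernel of $D\to\bar D$ is nilpotent, and the $p_j$ lift to orthogonal idempotents of $D$ with sum $1$. The image of the $j$-th idempotent has perverse cohomology $P^j$ in deg $j$ and none elsewhere. It is therefore isomorphic to $P^j[-j]$.
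\end{proof}

\section{Landau--Ginzburg models}

\subsection{Algebraic classes in vanishing cohomology}
Write $i$ for the inclusion of $(W=0)$, either in $S$ or in $Y$. We use the vanishing cycle functor in the form
\begin{equation}\label{phi}
\phi=i^*R\Gamma_{\{\re W\le0\}} .
\end{equation}
It is exact for the perverse $t$-structure and commutes with proper pushforward \cite{KS}. Enlarging supports gives a natural transformation $i^!\to\phi$. By \eqref{costalk} it induces
$$\cl:H^{\BM}_{d-k}(Y_0)\lra\cH^k .$$
This map is linear over $H^*(Y)$. By definition, $\cA^k$ is the image of the algebraic classes.

\begin{lemm}\label{act}
Let $(Y,W)$ be a Landau--Ginzburg model. Algebraic morphisms $K\to K[j]$ act on $\cH$ and preserve $\cA$. If $\Lambda_k$ induces the inverse of $\eta^k:P^{-k}\to P^k$, then it induces the inverse of $\eta^k:\cH^{-k}\to\cH^k$.
\end{lemm}

\begin{proof}
We have $\cH^k=H^k(\phi K)$, and $\cl$ is induced by $i^!K\to\phi K$. So the first statement follows from naturality and Section 2.2.

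The sheaf $\phi\QQ_Y$ is supported on the critical locus in $Y_0$. This locus is proper and $S$ is affine, so $\phi K$ has finite support. For such a complex, perverse and ordinary cohomology agree. Therefore
\begin{equation}\label{punctual}
\cH^k=H^0(\phi P^k),
\end{equation}
functorially in morphisms $K\to K[j]$. This gives the second statement.
\end{proof}

\subsection{Positivity}
We recall three results of Saito. Let $\phi_1$ be the unipotent part of $\phi$, and $N$ the logarithm of its monodromy.
\begin{enumerate}
\item[(S1)] The perverse sheaf $P^{-k}$ underlies a pure Hodge module of weight $d-k$. For $k\ge0$, its primitive part $\ker\eta^{k+1}$ is polarized, up to a sign depending only on $d$ and $k$, by $(\,\cdot\,,\eta^k\,\cdot\,)$. Here $(\ ,\ )$ is the Verdier pairing \cite[Thm.\,5.3.1]{Sa1}.
\item[(S2)] If $P$ is a polarized Hodge module of weight $w$, the weight filtration of $\phi_1P$ is the monodromy filtration centered at $w$. The induced pairing polarizes the kernel of $N$ on $\Gr_w\phi_1P$, up to a fixed sign \cite[\S5.2]{Sa1}.
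\item[(S3)] The map $i^!\to\phi$ factors through $\phi_1$, is compatible with mixed Hodge structures, and has image killed by $N$ \cite[\S2.24]{Sa2}.
\end{enumerate}
By (S3), $\cA$ lies in the unipotent part of $\cH$. The pairing in Theorem \ref{theo2} is the one induced there by Verdier duality through \eqref{punctual}. The operator $\eta$ is self-adjoint for it.

\begin{proof}[Proof of Theorem \ref{theo2}]
Lemma \ref{act} shows that $\eta^k:\cA^{-k}\to\cA^k$ is bijective. Hence $\cA$ has a Lefschetz decomposition
$$\cA^{-k}=\bigoplus_{j\ge0}\eta^j\cA^{-k-2j}_{\mathrm{prim}},\qquad \cA^{-l}_{\mathrm{prim}}=\cA^{-l}\cap\ker\eta^{l+1}.$$
It is orthogonal for the form $(x,\eta^ky)$. So it suffices to show that this form is definite on $\cA^{-k}_{\mathrm{prim}}$, for every $k\geq 0$.

Let $P\subset P^{-k}$ be the primitive part and put $w=d-k$. We may assume that $w$ is even, since otherwise $\cA^{-k}=0$. By \eqref{punctual} and exactness of $\phi$, the space $\cA^{-k}_{\mathrm{prim}}$ lies in $H^0(\phi_1P)$. Its elements are classes of cycles of codimension $w/2$ in $Y$. By (S3) they are rational classes in $W_w\cap F^{w/2}$, and they are killed by $N$.

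A nonzero rational class in $F^{w/2}$ cannot lie in $W_{w-1}$. So $\cA^{-k}_{\mathrm{prim}}$ injects into the space of rational classes of type $(w/2,w/2)$ in the kernel of $N$ on $\Gr_wH^0(\phi_1P)$. Since $\phi_1P$ has finite support, (S1) and (S2) say that this kernel is a Hodge structure polarized by $\pm(x,\eta^ky)$. A polarization is definite on Hodge classes.
\end{proof}

\section{Zero loci and $P$-fields}

\subsection{A general comparison}
Let $Z$ be a smooth projective variety and $E$ any vector bundle of rank $r\ge1$ on it. Let $s$ be a transversal section whose zero locus $X$ is nonempty of dimension $n$. Define $(Y,W)$ by \eqref{pfield}, so that $d=n+2r$. By transversality, the critical locus of $W$ is $X$, embedded by $p=0$. The definitions of $\cH$, $\cl$ and $\cA$ do not involve $S$, so they make sense here. Let $Y_X\subset Y_0$ be the restriction of the bundle $Y$ to $X$.

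\begin{prop}\label{compare}
The composite
$$\delta:H^{n+k}(X)\cong H^{\BM}_{d-k}(Y_X)\lra H^{\BM}_{d-k}(Y_0)\xrightarrow{\ \cl\ }\cH^k$$
is an isomorphism of $H^*(Z)$-modules. It maps the algebraic classes of $X$ onto $\cA$.
\end{prop}

\begin{proof}
The map $\delta$ is induced by a morphism of sheaves $\QQ_{Y_X}[n]\to\phi\QQ_Y[d]$. Near a point of $X$, the components $s_1,\dots,s_r$ of $s$ are part of a coordinate system and $W=\sum p_js_j$. So $\phi\QQ_Y[d]$ is a rank one local system on $X$, placed in degree $-n$, and the morphism factors through $\QQ_X[n]$.

By \eqref{phi}, the stalk of this local system is dual to the line spanned by the thimble $\{p_j=\bar s_j\}$ in the transversal $\CC^{2r}$. The thimble meets $Y_X=\{s=0\}$ transversally in one point. So $\QQ_X[n]\to\phi\QQ_Y[d]$ is an isomorphism. Since $Y_X$ retracts onto $X$, the map $\delta$ is an isomorphism. It is clearly linear over $H^*(Z)$ and sends algebraic classes into $\cA$.

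For the converse, note that $Y_0\setminus Y_X$ is a vector bundle of rank $r-1$ over $Z\setminus X$. By excision and homotopy invariance, the Chow groups of $Y_0$ are generated by cycles on $Y_X$ and by the refined products $Y_0\cdot[Y|_V]$ for subvarieties $V\subset Z$.

In $H^*_{Y_0}(Y)$, such a product is a multiple of the pullback under $W$ of the generator of $H^2_{\{0\}}(\CC)$. This generator maps to zero in $H^2_{\{\re\le0\}}(\CC)$, because that group vanishes. By \eqref{phi} the products have class zero in $\cH$. Hence $\cA$ is spanned by cycles on $Y_X$, and these are rationally equivalent to pullbacks of cycles on $X$.
\end{proof}

\subsection{The standard conjectures for $X$}
Suppose $E$ is semiample. Then there are finitely many functions on $Y$, homogeneous of one positive degree along the fibers, whose common zero set is $Z$. They define a finite map $Y\to Z\times\bbA^l$. So $Y\to\bbA^l$ is projective. Its Stein factorization is the affinization
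$$\pi:Y\lra S=\Spec H^0(Y,\cO_Y).$$
The zero section $Z$ is a fiber of $\pi$, and we call its image the vertex. The function $W$ comes from $S$, and $(Y,W)$ is a Landau--Ginzburg model. Every line bundle on $Y$ is pulled back from $Z$, so $\eta$ is the pullback of an ample class.

\begin{proof}[Proof of Theorem \ref{theo3}]
Let $\Lambda_k$ be a cycle given by $B(\pi)$. Through $\delta$ it acts on $H^*(X)$ by an operator $\lambda_k$ of degree $-2k$. By Lemma \ref{act}, $\lambda_k:H^{n+k}(X)\to H^{n-k}(X)$ is an isomorphism. We must show that $\lambda_k$ is an algebraic correspondence.

Pull $E$ and $s$ back to $Z\times X$. The zero locus is $X\times X$, the model is $(Y\times X,W)$, and its state space is $\cH\otimes H^*(X)$. The isomorphism of Proposition \ref{compare} for this model is $\delta\otimes1$.

The cycle $\Lambda_k\times\Delta_X$ is a relative correspondence for $Y\times X\to S$. It acts as $\lambda_k\otimes1$. By Lemma \ref{act} and Proposition \ref{compare}, $\lambda_k\otimes1$ preserves the algebraic classes of $X\times X$. In particular $(\lambda_k\otimes1)[\Delta_X]$ is algebraic. Up to transposition, this class is the correspondence $\lambda_k$. Hence $B(X)$ holds.
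\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{coro}]
By Theorems \ref{theo1} and \ref{theo3}, it suffices to check that the bundle is semiample and that the fibers of $\pi$ are of Lefschetz type.

(1) By definition $E$ is semiample, and the associated morphism from $\PP(E)$ has fibers of dimension at most two. Every fiber of $\pi$ other than $Z$ is finite over one of these, so it has dimension at most two. The fiber $Z$ satisfies $B$ by assumption.

(2) Let $Z$ be the Grassmann bundle, and let $V$ be the ample bundle on $M$ in the statement. Then $E$ is a quotient of the pullback of $V$. So $E$ is semiample and $Y\to\Tot(V^\vee)$ is projective. The affinization of $\Tot(V^\vee)$ contracts the zero section and has finite fibers elsewhere. Hence the fibers of $\pi$ are $Z$, which satisfies $B$, and connected components of fibers of $Y\to\Tot(V^\vee)$.

Fix a point of $M$ and a vector
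$$v\in\bigoplus_iS_{\lambda_i}A\otimes S_{\mu_i}A^\vee\otimes G_i^\vee$$
over it. Realize the Schur functors inside tensor powers. Contracting $v$ in all but one factor gives vectors in $A$ and in $A^\vee$. Let $A_v\subset A$ and $A'_v\subset A^\vee$ be their spans. Then $v$ lies in $\bigoplus_iS_{\lambda_i}U\otimes S_{\mu_i}U^\perp\otimes G_i^\vee$ if and only if
$$A_v\subset U\subset(A'_v)^\perp .$$
So every nonempty reduced fiber of $Y\to\Tot(V^\vee)$ is a Grassmannian.

(3) Let $M=\operatorname{Pic}^e(C)$, which satisfies $B$. Fix a reduced divisor $D$ on $C$ of large degree. A Poincar\'e bundle, normalized at a point of $C$, gives bundles $A$ and $G$ on $M$ with fibers $H^0(L(D))$ and $H^0(L(D)|_D)$. The bundle $A^\vee\otimes G$ is ample \cite{FL}. The scheme $G^r_e(C)$ is the zero locus of $U\to G$ on the Grassmann bundle of $(r+1)$-planes in $A$. For a Petri general curve it is empty or smooth of the expected dimension \cite[Ch.\,IV,\,V]{ACGH}, so the section is transversal. Now apply (2).
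\end{proof}

\section{Appendix}

We check that Theorem \ref{theo2} applies to the gauged linear sigma models of \cite{FJR}, whatever the shape of their critical loci. Let $V$ be a representation of a reductive group $G$. Fix a character of $G$ for which $V^{ss}=V^s\ne\emptyset$. Then $Y=V^s/G$ is an orbifold, and
$$\pi:Y\lra S=\Spec\CC[V]^G$$
is projective.

\begin{lemm}\label{git}
The pure part of the homology of every fiber of $\pi$ is spanned by algebraic cycles.
\end{lemm}

\begin{proof}
Let $v\in V$ have closed orbit, and let $F$ be the fiber of $\pi$ over its image in $S$. Let $H$ be the stabilizer of $v$, which is reductive, and let $V'\subset V$ be an $H$-stable complement to the tangent space of the orbit. By Luna's slice theorem \cite{Lu}, the fiber of $V\to S$ through $v$ is $G\times_H(v+\cN)$, where $\cN$ is the null cone of $H$ in $V'$. Put
$$\Omega=\{x\in V':v+x\in V^s\}.$$
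Up to nilpotents, $F$ is the coarse space of the proper Deligne--Mumford stack $[(\cN\cap\Omega)/H]$.

By the Hilbert--Mumford criterion, $\cN$ is a finite union of sets $H\cdot V'_\gamma$. Here $\gamma$ is a one-parameter subgroup of $H$, and $V'_\gamma$ is the sum of its positive weight spaces. The subspace $V'_\gamma$ is stable under a Borel subgroup $B_\gamma$ of the identity component of $H$. The stacks
$$F_\gamma=[(V'_\gamma\cap\Omega)/B_\gamma]$$
are smooth. They are representable and proper over $[(\cN\cap\Omega)/H]$, and they cover it. So the pure part of $H_*(F)$ is spanned by the images of the $H_*(F_\gamma)$.

Each $F_\gamma$ is open in $[V'_\gamma/B_\gamma]$. Restriction from a smooth stack to an open substack is surjective on $W_jH^j$. Since $F_\gamma$ is smooth and proper, its cohomology is pure. Hence $H^*(BB_\gamma)\to H^*(F_\gamma)$ is surjective. The source is generated by first Chern classes of line bundles, so $H_*(F_\gamma)$ is algebraic by Poincar\'e duality.
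\end{proof}

Combining Lemma \ref{git} with Theorems \ref{theo1} and \ref{theo2} gives the following.

\begin{theo}
Let $W\in\CC[V]^G$ be nonconstant, with proper critical locus in $Y_0$. Then $\eta^k:\cA^{-k}\to\cA^k$ is bijective for all $k\ge0$, and numerical and homological equivalence agree on $(Y,W)$.
\end{theo}

\end{document}
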